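\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Critical Lebesgue bounds for energy-supercritical NLS]
{The defocusing energy-supercritical NLS in high dimensions:
critical Lebesgue bounds imply scattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing nonlinear Schr\"odinger equation with nonlinearity
$|u|^pu$, where $p$ is an even integer, in dimensions $d\geq5$. We show that a
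solution with data in the critical Sobolev space is global and scatters as soon
as it stays bounded in the scale-invariant Lebesgue space $L^{dp/2}$. No
symmetry is assumed. This is the analogue for these equations of the
Escauriaza--Seregin--\v{S}ver\'ak theorem for Navier--Stokes.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq5$ and let $p\geq2$ be an even integer. This paper concerns the
Cauchy problem
\begin{equation}\label{nls}
\begin{cases}
(i\partial_t+\Delta)u=F(u):=|u|^pu,\\
u(0)=u_0,
\end{cases}
\end{equation}
for a complex-valued function on $\R_t\times\R^d_x$. The scaling symmetry
\begin{equation}\label{scaling}
u^{[\ell]}(t,x):=\ell^{2/p}u(\ell^2t,\ell x)
\end{equation}
preserves the norms of $\dot H^{s_c}(\R^d)\subset L^q(\R^d)$, where
\[
s_c:=\tfrac d2-\tfrac2p\geq\tfrac32,\qquad q:=\tfrac{dp}2 .
\]
In particular, \eqref{nls} is energy-supercritical. Smooth solutions can blow
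up in finite time. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} proved
this for $(d,p)=(5,8)$, $(6,4)$, $(8,2)$, $(9,2)$, and Buck, Carballeira,
G\'omez-Serrano and Shi \cite{BCGS} constructed asymptotically self-similar
blowup in several cases, including $(d,p)=(5,6)$.

One would like to know which scale-invariant quantities must become large at a
singularity. Using the method of Kenig and Merle \cite{KM}, Killip and
Vi\c{s}an \cite{KV} proved that solutions bounded in $\dot H^{s_c}$ are global
and scatter, for the cubic equation and for a range of other powers in
dimensions $d\geq5$; they also indicated that their method extends to every
even $p$. Results in lower dimensions include \cite{Bulut,DMMZ,MMZ,Murphy3d}.
For the Navier--Stokes equations, Escauriaza, Seregin and \v{S}ver\'ak
\cite{ESS} showed that a bound on the critical \emph{Lebesgue} norm already
prevents blowup. Merle and Rapha\"el \cite{MR} proved the divergence of this
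norm for radial blowup solutions of focusing, energy-subcritical NLS. To our
knowledge, it has remained open whether the critical Lebesgue norm controls the
solutions of \eqref{nls}. We show that it does.

\begin{definition}[Solution]\label{D:solution}
A \emph{solution} to \eqref{nls} on an interval $I\ni0$ is a function
$u\in C(I;\dot H^{s_c})\cap L^{p(d+2)/2}_{\rm loc}(I;L^{p(d+2)/2})$ with
\[
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}F(u(t'))\,dt'\qquad(t\in I).
\]
It \emph{scatters} forward in time if $\sup I=\infty$ and $e^{-it\Delta}u(t)$
converges in $\dot H^{s_c}$ as $t\to\infty$.
\end{definition}

\begin{theorem}\label{T:main}
Let $d\geq5$ and let $p\geq2$ be an even integer. Let $u$ be a solution to
\eqref{nls} with maximal forward lifespan $[0,T_+)$, and suppose that
\[
\|u_0\|_{\dot H^{s_c}}\leq E\qquad\text{and}\qquad
\sup_{0\leq t<T_+}\|u(t)\|_{L^{dp/2}}\leq A .
\]
Then $T_+=\infty$, the solution scatters forward in time, and
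\[
\|u\|_{L^\infty_t\dot H^{s_c}_x([0,\infty)\times\R^d)}
+\|u\|_{L^{p(d+2)/2}_{t,x}([0,\infty)\times\R^d)}\leq C(d,p,A,E).
\]
The same holds backward in time.
\end{theorem}

Thus $\limsup_{t\to T_+}\|u(t)\|_{L^{dp/2}}=\infty$ whenever $u$ blows up or
fails to scatter. The exactly self-similar solution of \cite{BCGS} has a
profile that decays like $|x|^{-2/p}$, so it is bounded in weak $L^{dp/2}$ and
misses the Lebesgue space only logarithmically. Our constant $C(d,p,A,E)$ is
not effective, and we do not treat $d=3,4$ or powers that are not even
integers.

The hypothesis of Theorem~\ref{T:main} controls no derivatives. Moreover,
$e^{it\Delta}$ is unbounded on $L^q$, so the usual construction of a minimal
blowup solution by stability theory is not available in this norm. Finally,
the $L^q$-norm is Galilean invariant. It allows concentrations of the solution
to travel at arbitrarily large speeds and to accelerate indefinitely.

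We need only the following local theory. As $F$ is a polynomial, it follows
from Strichartz estimates, the fractional product rule and the contraction
principle; see \cite{CW,KV}.

\begin{theorem}[Local well-posedness]\label{T:lwp}
Each $u_0\in\dot H^{s_c}$ generates a unique maximal solution $u$ to
\eqref{nls}. On compact subintervals of its lifespan,
$|\nabla|^{s_c}F(u)\in L^{2(d+2)/(d+4)}_{t,x}$. If
$u\in L^{p(d+2)/2}_{t,x}([0,T_+)\times\R^d)$, then $T_+=\infty$ and $u$
scatters forward in time.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{T:main}}

We work in the weak Lebesgue space $X=L^{b,\infty}(\R^d)$, where the exponent
$b$, fixed in Section~\ref{S:notation}, is slightly smaller than
$r:=\frac{2d}{d-2}$. Set $\gamma:=\frac db-\frac2p$, so that
$\sup_NN^\gamma\|P_{>N}u\|_X$ is scale invariant, and let
\[
\D f(t):=-i\int_{-\infty}^te^{i(t-t')\Delta}f(t')\,dt' .
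\]
In Section~\ref{S:duhamel} we show that $\psi\mapsto\D(\rho\psi)$ is bounded
on $L^\infty_tX$ when $\rho\in L^\infty_tL^{d/2}_x$, and we prove a
corresponding inverse theorem. The hypothesis of Theorem~\ref{T:main} says
exactly that $|u|^p$ is such a potential $\rho$.

The objects that we extract from a counterexample are weak solutions without
incoming radiation.

\begin{definition}[Ancient solutions]
An \emph{ancient solution} is a function $U$ on $(-\infty,0]\times\R^d$ such
that $A(U):=\sup_{t\leq0}\|U(t)\|_{L^q}<\infty$ and, for every $N>0$,
\begin{equation}\label{ancient}
P_{>N}U\in L^\infty_tX\quad\text{and}\quad
P_{>N}U(t)=\D P_{>N}F(U)(t)\quad\text{for all }t\leq0 .
\end{equation}
We write $\B$ for the class of ancient solutions in $L^\infty_tX$, and $\K$
for the class of ancient solutions with
$\sup_{N>0}N^\gamma\|P_{>N}U\|_{L^\infty_tX}<\infty$.
\end{definition}

Ancient solutions are weakly continuous in $L^q$ and satisfy the equation in
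the sense of distributions. The class $\K$ arises from ordinary rescaling. The
class $\B$ arises when we follow a concentration whose speed is much larger
than its natural frequency, and no regularity survives that limit.

\begin{theorem}[Reduction to ancient solutions]\label{T:ancient}\leavevmode
\begin{itemize}
\item[(i)] If $U\in\K$ is nonzero, there is a nonzero $V\in\B$ with
$A(V)\leq A(U)$.
\item[(ii)] If $\B=\{0\}$, then Theorem~\ref{T:main} holds.
\end{itemize}
\end{theorem}

This is proved in Section~\ref{S:ancient}. We then suppose that $\B\neq\{0\}$
and put
\[
A_*:=\inf\{A(U):U\in\B,\ U\neq0\}.
\]
In Section~\ref{S:ap} we show that elements of $\B$ have finite, conserved
mass, and that those with $A(U)$ close to $A_*$ are compact up to symmetries.

\begin{definition}[Almost periodic solutions]
We call $U\in\B$ \emph{almost periodic} if there are a function $x(t)$ and a
Lipschitz function $\xi(t)$, both $\R^d$-valued, such that
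$\{e^{-ix\cdot\xi(t)}U(t,x+x(t)):t\leq0\}$ is precompact in $L^b$.
\end{definition}

\begin{theorem}[Reduction to almost periodic solutions]\label{T:ap}
If $\B\neq\{0\}$, there are an almost periodic $U\in\B$ and $\delta>0$ such
that $\|U(t)\|_{L^2}\equiv1$, $\inf_{t\leq0}\|U(t)\|_X>0$, and
\begin{equation}\label{smallsets}
\sup_{t\leq0}\ \sup_{|S|\leq\delta}\|U(t)\|_{L^q(S)}<A_* .
\end{equation}
\end{theorem}

By \eqref{smallsets}, no nonzero ancient solution can appear inside $U$ at
small scales. In Section~\ref{S:regularity} we turn this into half a
derivative of smoothness relative to the moving frequency $\xi(t)$.

\begin{proposition}[Additional regularity]\label{P:reg}
Let $U$ be as in Theorem~\ref{T:ap}, and let $v(t):=e^{-ix\cdot\xi(t)}U(t)$.
Then $\|P_{>N}v\|_{L^\infty_tL^r_x}=o(N^{-1/2})$ as $N\to\infty$.
\end{proposition}

This is just enough for a truncated interaction Morawetz inequality, which we
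use in Section~\ref{S:morawetz} to show that $U$ cannot exist. That section is
the only place where the defocusing sign matters.

\section{Notation and useful lemmas}\label{S:notation}

\subsection{Some notation}
We write $\|\cdot\|_k$ for the norm of $L^k(\R^d)$. Implicit constants may
depend on $d$, $p$ and the bounds $A$, $B$, $E$ in force. Norms in time are
over $(-\infty,0]$ unless indicated. We pass to subsequences without
relabeling. Note that
\[
2<r<p+2\leq2p<q\qquad\text{and}\qquad r'<\tfrac q{p+1}.
\]
For $\frac{2(d-1)}{d-2}<b<r$, define $c$, $\theta$, $\beta$ by
\[
\tfrac1c=\tfrac1b+\tfrac2d,\qquad
\tfrac1r=\tfrac\theta b+\tfrac{1-\theta}q,\qquad
\beta=\big(\tfrac d2-1\big)\big(1-\tfrac2b\big).
\]
Then $1<c<r'$. As $b\to r$ we have $\theta\to1$ and
$\beta\to\frac{d-2}d\geq\frac35$, so we may fix $b$ with
\begin{equation}\label{choice}
\theta\beta>\tfrac12 .
\end{equation}
Let $X=L^{b,\infty}$, normed by $\|g\|_X=\sup_S|S|^{\frac1b-1}\int_S|g|$, and
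let $Y=L^{c,\infty}$. We have
\begin{equation}\label{interp}
\|g\|_r\lesssim\|g\|_X^\theta\|g\|_q^{1-\theta}.
\end{equation}

Let $Q_R=[-R,0]\times\{|x|\leq R\}$. A sequence bounded in $L^\infty_tL^q_x$
\emph{converges locally} if it converges in $L^1(Q_R)$ for every $R$. It then
converges in $L^k(Q_R)$ for all $k<q$, so its nonlinearities converge in
$L^1(Q_R)$. The Galilean transformations
\[
(\Gamma_{x_0,\xi_0}u)(t,x):=e^{-i(x\cdot\xi_0+t|\xi_0|^2)}u(t,x+x_0+2t\xi_0)
\]
commute with $F$ and $\D$, and shift spatial frequencies by $-\xi_0$.

\subsection{Basic harmonic analysis}
Fix a smooth radial $\varphi$ that equals $1$ on $\{|\xi|\leq1\}$ and vanishes
outside $\{|\xi|\leq2\}$. For $N>0$, let $P_{\leq N}$ have symbol
$\varphi(\xi/N)$, and let $P_{>N}=1-P_{\leq N}$,
$P_N=P_{\leq N}-P_{\leq N/2}$, $P_{>0}=1$. We abbreviate $u_{>N}=P_{>N}u$, and
so on. Sums over frequencies are dyadic. These operators are uniformly bounded
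on Lebesgue and Lorentz spaces, and we use Bernstein's inequalities freely.

Fix a dyadic $K\geq8(p+1)$. As $F$ is a polynomial of degree $p+1$,
\begin{equation}\label{support}
P_{>N}F(u)=P_{>N}\big[F(u)-F(u_{\leq N/K})\big].
\end{equation}
The bound $|F(u)-F(w)|\lesssim(|u|+|w|)^p|u-w|$ and H\"older's inequality give
\begin{align}
\|F(u)-F(w)\|_Y&\lesssim
(\|u\|_{L^{q,\infty}}+\|w\|_{L^{q,\infty}})^p\|u-w\|_X,\label{FY}\\
\|F(u)-F(w)\|_{r'}&\lesssim(\|u\|_q+\|w\|_q)^p\|u-w\|_r.\label{Fr}
\end{align}
In particular, if $\|u\|_q\leq A$, then
\begin{equation}\label{Fhigh}
\|P_{>N}F(u)\|_Y\lesssim\|u_{>N/K}\|_X,\qquad
\|P_{>N}F(u)\|_{r'}\lesssim\|u_{>N/K}\|_r .
\end{equation}

\begin{lemma}\label{L:weak}
Suppose $\|g_{>N}\|_X\leq BN^{-\gamma}$ for all $N$. If
$\|P_Ng\|_\infty\leq\eta N^{2/p}$ for all $N$ in a set
$\mathcal N\subset2^{\mathbb Z}$, then
$\|\sum_{N\in\mathcal N}P_Ng\|_{L^{q,\infty}}\lesssim\eta^{1-b/q}$.
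\end{lemma}

\begin{proof}
Given $\lambda>0$, choose $M\sim(\lambda/\eta)^{p/2}$ so that the terms with
$N\leq M$ contribute at most $\lambda/2$ at every point. The other terms have
total $X$-norm $O(M^{-\gamma})$. As $\gamma bp/2=q-b$, the sum exceeds
$\lambda$ in modulus on a set of measure
$\lesssim\lambda^{-b}M^{-\gamma b}\sim\lambda^{-q}\eta^{q-b}$.
\end{proof}

\subsection{Strichartz estimates}
We use the dispersive estimate
$\|e^{it\Delta}\|_{L^k\to L^{k'}}\lesssim|t|^{-d(\frac1k-\frac12)}$ for
$1\leq k\leq2$, and the local smoothing estimate \cite{CS}, which says that
$e^{it\Delta}$ maps $L^2$ into $L^2_{\rm loc}H^{1/2}_{\rm loc}$. We also need
the Lorentz form of the endpoint Strichartz estimate.

\begin{lemma}[Strichartz estimates, {\cite[Theorem 10.1]{KT}}]\label{L:str}
Let $(i\partial_t+\Delta)w=f$ on an interval $J\ni t_1$. Let $(a,k)$ and
$(\tilde a,\tilde k)$ satisfy $a,\tilde a\geq2$ and
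$\frac2a+\frac dk=\frac2{\tilde a}+\frac d{\tilde k}=\frac d2$. Then
\[
\|w\|_{L^a(J;L^{k,2})}\lesssim\|w(t_1)\|_2
+\|f\|_{L^{\tilde a'}(J;L^{\tilde k',2})}.
\]
\end{lemma}

This contains the usual estimates, because $L^{k,2}\subset L^k$ and
$L^{\tilde k'}\subset L^{\tilde k',2}$. If $w(t_1)\in L^2$ and
$f\in L^2(J;L^{r'})$, approximation by smooth functions shows that
$w\in C(J;L^2)$ and
\begin{equation}\label{mass}
\|w(t)\|_2^2=\|w(t_1)\|_2^2+2\Im\int_{t_1}^t\!\int\bar wf\,dx\,dt' .
\end{equation}

\subsection{Concentration-compactness}
The following is a consequence of the refined Strichartz inequality of
B\'egout and Vargas \cite{BV}; see \cite[\S4.4]{Clay}.

\begin{lemma}[Inverse Strichartz inequality]\label{L:inverse}
Let $g_n$ be bounded in $L^2$, with
$\|e^{it\Delta}g_n\|_{L^{2(d+2)/d}_{t,x}(\R\times\R^d)}\gtrsim1$. Along a
subsequence, there are $\phi$ with $\hat\phi\in C_c^\infty$ and parameters
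$\lambda_n>0$, $t_n\in\R$, $y_n,\xi_n\in\R^d$ such that
\[
|\langle e^{it_n\Delta}g_n,\phi_n\rangle|\gtrsim1,\qquad
\phi_n(x):=\lambda_n^{-d/2}e^{ix\cdot\xi_n}
\phi\big(\tfrac{x-y_n}{\lambda_n}\big).
\]
\end{lemma}

\section{The Duhamel operator}\label{S:duhamel}

For a Schwartz function $\phi$ we have
$\|e^{it\Delta}\phi\|_{L^{c',1}}\lesssim_\phi
\langle t\rangle^{-d(\frac1c-\frac12)}$, which is integrable because $c<r'$.
Hence $\D f(t)$ is a tempered distribution for each $f\in L^\infty_tY$, and
\begin{equation}\label{weakD}
f_n\to f\text{ weak-$*$ in }L^\infty_tY,\ \ t_n\to t
\quad\Longrightarrow\quad\D f_n(t_n)\to\D f(t)\text{ in }\mathcal S' .
\end{equation}
The next estimate resembles Yamazaki's for the Stokes semigroup
\cite{Yamazaki}. Its proof is the dyadic argument of Keel and Tao \cite{KT},
with the time-localized bounds of Foschi \cite{Foschi} and Vilela
\cite{Vilela}.

\begin{lemma}\label{L:D}
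We have $\sup_{t\leq0}\|\D f(t)\|_X\lesssim\|f\|_{L^\infty_tY}$. Moreover,
$\D$ maps bounded subsets of $L^\infty_tY$ to precompact subsets of
$L^1(Q_R)$, for every $R$.
\end{lemma}

\begin{proof}
For dyadic $\tau$, let
$\D_\tau f(t)=-i\int_{t-2\tau}^{t-\tau}e^{i(t-t')\Delta}f(t')\,dt'$. The bound
\begin{equation}\label{piece}
\|\D_\tau f(t)\|_{b_1}\lesssim
\tau^{\frac12-\frac d2(\frac1{c_1}-\frac1{b_1})}
\|f\|_{L^2([t-2\tau,t-\tau];L^{c_1})}
\end{equation}
holds for $(\frac1{c_1},\frac1{b_1})=(1,0)$, $(\frac12,\frac12)$ and
$(\frac1{r'},\frac12)$, by dispersion, unitarity and Lemma~\ref{L:str},
respectively. By interpolation it holds on the triangle with these vertices.
The condition $\frac{2(d-1)}{d-2}<b<r$ says that $(\frac1c,\frac1b)$ is an
interior point of the triangle.

Let $\|f\|_{L^\infty_tY}\leq1$ and $f^j:=f1_{\{2^j\leq|f|<2^{j+1}\}}$. Then
$\|f^j(t)\|_{c_1}\lesssim2^{j(1-c/c_1)}$, so
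\[
\|\D_\tau f^j(t)\|_{b_1}\lesssim
2^{j(1-c/c_1)}\tau^{1-\frac d2(\frac1{c_1}-\frac1{b_1})}.
\]
Both exponents vanish at $(c_1,b_1)=(c,b)$. We perturb $c_1$ according to the
sign of $j$, and then $b_1$ according to the sign of $\log\tau$. This gives
$\eps>0$ such that
\begin{equation}\label{offdiag}
\|\D_\tau f^j(t)\|_{L^1+L^\infty}\lesssim
2^{-\eps|j|}\min\{\tau,\tau^{-1}\}^\eps .
\end{equation}
Summing, $\int_S|\D f(t)|\lesssim1$ whenever $|S|=1$. The rescaling
\begin{equation}\label{sharp}
f^{\langle\ell\rangle}(t,x):=\ell^{d/c}f(\ell^2t,\ell x),\qquad
\D f^{\langle\ell\rangle}(t,x)=\ell^{d/b}(\D f)(\ell^2t,\ell x),
\end{equation}
preserves the norms of $f$ in $L_t^\infty Y$ and of $\D f$ in $L_t^\infty X$.
The first claim follows.

By \eqref{offdiag}, it is enough to prove compactness of
$f\mapsto\D_\tau f^j$ for fixed $\tau$ and $j$. The functions $f^j$ are
bounded in $L^\infty_tL^2_x$. By local smoothing and Minkowski's inequality,
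the functions $\D_\tau f^j$ are bounded in $L^2_{\rm loc}H^{1/2}_{\rm loc}$.
Their time derivatives are bounded in $L^\infty_tH^{-2}_x$, so the
Aubin--Lions lemma applies.
\end{proof}

For $U\in\B$ we have $F(U)\in L^\infty_tY$ by \eqref{FY}, and letting $N\to0$
shows that \eqref{ancient} is equivalent to $U=\D F(U)$. Thus $\B$ is Galilean
invariant. Both $\B$ and $\K$ are invariant under \eqref{scaling}, under
spatial translations, and under $U\mapsto U(t_0+\cdot)$ with $t_0\leq0$.

\begin{lemma}[Concentration on a tube]\label{L:tube}
Let $f_n$ be bounded in $L^\infty_tY$, let $N_n\geq0$, and suppose
$\|\D P_{>N_n}f_n(0)\|_X\gtrsim1$. Along a subsequence, there are $\ell_n>0$,
$x_n,\xi_n\in\R^d$ and $R<\infty$ such that
\[
\|\Gamma_{x_n,\xi_n}f_n^{\langle\ell_n\rangle}\|_{L^1(Q_R)}\gtrsim1
\qquad\text{and}\qquad\ell_nN_n\leq|\xi_n|+R .
\]
\end{lemma}

\begin{proof}
Choose sets $S_n$ that nearly attain the $X$-norm, and rescale by
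\eqref{sharp} with $\ell_n=|S_n|^{1/d}$. This replaces $N_n$ by $\ell_nN_n$,
and we may assume that $|S_n|=\ell_n=1$. Then
$\|P_{>N_n}\D f_n(0)\|_{L^1+L^\infty}\gtrsim1$. By \eqref{offdiag}, there are
fixed $\tau$ and $j$ such that $g_n:=P_{>N_n}\D_\tau f_n^j(0)$ satisfies
$\|g_n\|_2\gtrsim1$ along a subsequence.

The functions $f_n^j$ are bounded in $L^\infty_t(L^1\cap L^\infty)$. Hence
$g_n$ is bounded in $L^2$ and, with $J=[-2\tau,-\tau]$,
\[
1\lesssim\|g_n\|_2^2\leq
\int_J|\langle P_{>N_n}f_n^j(t),e^{it\Delta}g_n\rangle|\,dt
\lesssim\|e^{it\Delta}g_n\|_{L^{2(d+2)/d}_{t,x}} .
\]
Lemma~\ref{L:inverse} now gives
\begin{equation}\label{pairing}
\int_J|\langle f_n^j(t),\psi_n(t)\rangle|\,dt\gtrsim1,\qquad
\psi_n(t):=P_{>N_n}e^{i(t-t_n)\Delta}\phi_n .
\end{equation}
The integrand is
$\lesssim\min\{1,(\lambda_n+|t-t_n|/\lambda_n)^{-d/2}\}$, by the $L^2$ and
$L^\infty$ bounds on $\psi_n(t)$. Thus \eqref{pairing} forces
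$\lambda_n\sim1$ and $|t_n|\lesssim1$. Since $\psi_n\neq0$ and $\hat\phi$ has
compact support, we also get $N_n\leq|\xi_n|+O(1)$.

Let $x_n=y_n-2t_n\xi_n$. Up to a constant phase,
$\Gamma_{x_n,\xi_n}\psi_n(t)$ has Fourier transform
\[
\big[1-\varphi\big(\tfrac{\xi+\xi_n}{N_n}\big)\big]
e^{-i(t-t_n)|\xi|^2}\lambda_n^{d/2}\hat\phi(\lambda_n\xi),
\]
where the bracket is $1$ if $N_n=0$. Every subsequence of the brackets has a
further subsequence that converges boundedly almost everywhere. These functions
therefore form a precompact subset of $L^2$ as $n$ and $t\in J$ vary. In
particular, the mass of $\Gamma_{x_n,\xi_n}\psi_n(t)$ outside a large ball is
uniformly small. By \eqref{pairing},
$\|\Gamma_{x_n,\xi_n}f_n^j\|_{L^2(Q_R)}\gtrsim1$ for some $R$. As
$|f_n^j|^2\leq2^{j+1}|f_n|$, the lemma follows.
\end{proof}

\section{Reduction to ancient solutions}\label{S:ancient}

We prove two compactness results and deduce Theorem~\ref{T:ancient} from them.
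Both are used again in Section~\ref{S:regularity}, so we state them in a common
framework.

Call $(u,z)$ a \emph{Duhamel pair} if $\sup_{t\leq0}\|u(t)\|_q<\infty$ and the
following hold. First, for some $T\in[0,\infty]$, the function $u$ vanishes for
$t<-T$ and solves the equation in distributions for $-T<t<0$. Second, for every
$N>0$ we have $u_{>N}\in L^\infty_tX$ and
\begin{equation}\label{pair}
u_{>N}(t)=z_{>N}(t)+\D P_{>N}F(u)(t)\qquad(t\leq0).
\end{equation}
An ancient solution gives a pair with $z=0$. A solution on $[-T,0]$, extended
by zero, gives a pair with $z(t)=1_{t\geq-T}\,e^{i(t+T)\Delta}u(-T)$.

\subsection{Two limiting procedures}

\begin{lemma}\label{L:K}
Let $(u_n,z_n)$ be Duhamel pairs with $\sup_t\|u_n(t)\|_q\leq A$. Suppose that
for every $N>0$ we have
$\limsup_n\|P_{>N}u_n\|_{L^\infty_tX}\leq BN^{-\gamma}$, and that
$P_{>N}z_n(t)\to0$ in $X$ locally uniformly in $t$. Then a subsequence
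converges locally to some $V\in\K$ with $A(V)\leq A$ and
$\|V_{>N}\|_{L^\infty_tX}\leq BN^{-\gamma}$. Moreover,
$u_n(t_n)\rightharpoonup V(t)$ in $L^q$ whenever $t_n\to t$.
\end{lemma}

\begin{proof}
By \eqref{pair}, \eqref{Fhigh} and Lemma~\ref{L:D}, the sequence $P_{>N}u_n$
is precompact in $L^1(Q_R)$. Also $|P_{\leq N}u_n|\lesssim N^{2/p}$. So a
subsequence converges locally to some $V$, and
$P_{>N}F(u_n)\to P_{>N}F(V)$ weak-$*$ in $L^\infty_tY$. By \eqref{weakD},
$P_{>N}u_n(t_n)\to\D P_{>N}F(V)(t)$ in $\mathcal S'$ for every $N$. Thus
$u_n(t_n)$ has a weak limit in $L^q$ that depends only on $t$. It equals $V(t)$
for almost every $t$, and we take it as the definition of $V(t)$.
\end{proof}

When the scale-invariant bound in Lemma~\ref{L:K} fails, we find instead an
element of $\B$ in a rapidly moving frame.

\begin{proposition}\label{P:B}
Let $(u_n,z_n)$ be Duhamel pairs with $\sup_t\|u_n(t)\|_q\leq A$. Let $N_n>0$
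and $\alpha_n:=\|P_{>N_n}u_n(0)\|_X$. Suppose that
$N_n^\gamma\alpha_n\to\infty$ and that, for each fixed $\kappa\in(0,1]$ and
large $n$,
\begin{equation}\label{hyp}
\|P_{>\kappa N_n}u_n\|_{L^\infty_tX}\lesssim_\kappa\alpha_n,\qquad
\sup_{t\in J_n}\|P_{>\kappa N_n}z_n(t)\|_X=o(\alpha_n).
\end{equation}
Here either $J_n=(-\infty,0]$, or else $J_n=[-L_n,0]$ with $L_n\to\infty$ and
$u_n$ is bounded in $L^\infty_tL^2_x$. Then there are $x_n$, $\xi_n$ and
$\ell_n\sim\alpha_n^{1/\gamma}$ such that a subsequence of
$\Gamma_{x_n,\xi_n}u_n^{[\ell_n]}$ converges locally to a nonzero $V\in\B$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of frame.} Let $u_n':=P_{\leq N_n/K}u_n$ and
$f_n:=\alpha_n^{-1}[F(u_n)-F(u_n')]$. By \eqref{FY} and \eqref{hyp}, $f_n$ is
bounded in $L^\infty_tY$. By \eqref{support}, \eqref{pair} and \eqref{hyp},
$\|\D P_{>N_n}f_n(0)\|_X\to1$. Let $\ell_n,x_n,\xi_n,R$ be given by
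Lemma~\ref{L:tube}, and write $\Gamma_n=\Gamma_{x_n,\xi_n}$.

We replace $u_n$ and $z_n$ by $u_n^{[\ell_n]}$ and $z_n^{[\ell_n]}$. Then
$N_n$, $\alpha_n$, $f_n$, $J_n$ become $\ell_nN_n$,
$\ell_n^{-\gamma}\alpha_n$, $f_n^{\langle\ell_n\rangle}$, $\ell_n^{-2}J_n$,
and we keep the old names for them. The claim about $\ell_n$ now reads
$\alpha_n\sim1$. We have
\begin{equation}\label{conc}
\|\Gamma_n[F(u_n)-F(u_n')]\|_{L^1(Q_R)}\gtrsim\alpha_n,\qquad
N_n\leq|\xi_n|+R .
\end{equation}
The $L^q$ bound gives $\alpha_n\lesssim1$. The product $N_n^\gamma\alpha_n$ is
unchanged by the rescaling, so $N_n\to\infty$ and $|\xi_n|\geq N_n/2$ for large
$n$. Since $b>2$, \eqref{hyp} gives
$\|\Gamma_n(u_n-u_n')\|_{L^2(Q_R)}\lesssim\alpha_n$. Thus \eqref{conc} and the
Cauchy--Schwarz inequality yield
\begin{equation}\label{nontrivial}
\|\Gamma_nu_n\|_{L^{2p}(Q_R)}+\|\Gamma_nu_n'\|_{L^{2p}(Q_R)}\gtrsim1 .
\end{equation}
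By interpolation with $L^q$, this implies
$\|u_n\|_{L^\infty_tL^2_x}\gtrsim1$. If the original sequence was bounded in
$L^\infty_tL^2_x$, it follows that $\ell_n\lesssim1$. In both cases, therefore,
the intervals $J_n$ exhaust $(-\infty,0]$.

\emph{Step 2: slow waves are negligible in the moving frame.} Let $w_n$ be
either $P_{\leq\kappa|\xi_n|}u_n$ or $P_{\leq\kappa|\xi_n|}u_n'$. We claim
that, for every $R'$,
\begin{equation}\label{slow}
\lim_{\kappa\to0}\limsup_{n\to\infty}\|\Gamma_nw_n\|_{L^2(Q_{R'})}=0 .
\end{equation}
We have $\|w_n(t)\|_q\lesssim1$ and
$\|\nabla w_n(t)\|_q\lesssim\kappa|\xi_n|$. On the interval where $u_n$ solves
the equation, $(i\partial_t+\Delta)w_n=G_n$ with $G_n$ bounded in
$L^\infty_tL^{q/(p+1)}_x$, so that
\[
\partial_t|w_n|^2+2\nabla\cdot\Im(\bar w_n\nabla w_n)=2\Im(\bar w_nG_n).
\]
Before that interval $w_n$ vanishes. We multiply by $\psi(x-x_n-2t\xi_n)$ with
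$\psi\in C_c^1$, integrate over the part of the interval lying in $[-R',0]$,
and divide by $2|\xi_n|$. Since $q>p+2$, we obtain
\begin{equation}\label{transport}
\Big|\int_{-R'}^0\!\int(\omega_n\cdot\nabla\psi)\,|\Gamma_nw_n|^2\,dx\,dt\Big|
\lesssim\kappa+|\xi_n|^{-1},\qquad\omega_n:=\tfrac{\xi_n}{|\xi_n|}.
\end{equation}
The constant depends on $\psi$ only through its $C^1$-norm and the measure of
its support.

Take $0\leq\chi\in C_c^\infty$ equal to $1$ on $\{|x|\leq R'\}$, and for
$L\geq1$ put
\[
\chi_L(x)=\frac1L\int_0^L\chi(x-a\omega_n)\,da,\qquad
\psi(x)=\frac1L\int_0^L\!\!\int_0^a\chi(x-a'\omega_n)\,da'\,da .
\]
Then $\omega_n\cdot\nabla\psi=\chi-\chi_L$. Also $\|\chi_L\|_1\lesssim1$ and
$\|\chi_L\|_\infty\lesssim L^{-1}$, so
$\|\chi_L\|_{(q/2)'}\lesssim L^{-2/q}$. Now \eqref{transport} gives
\[
\limsup_n\|\Gamma_nw_n\|^2_{L^2(Q_{R'})}\leq C_{R'}L^{-2/q}+C_{R',L}\,\kappa .
\]
Letting $\kappa\to0$ and then $L\to\infty$ proves \eqref{slow}.

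\emph{Step 3: the limit.} Because $|\xi_n|\geq N_n/2$, we may write
$P_{>\kappa|\xi_n|}=P_{>\kappa|\xi_n|}P_{>\kappa N_n/4}$. By \eqref{hyp} and
\eqref{Fhigh},
\begin{equation}\label{fast}
\|P_{>\kappa|\xi_n|}u_n\|_{L^\infty_tX}
+\|P_{>\kappa|\xi_n|}F(u_n)\|_{L^\infty_tY}\lesssim_\kappa\alpha_n\lesssim1,
\end{equation}
and $P_{>\kappa|\xi_n|}z_n\to0$ in $X$ locally uniformly in time. By
\eqref{pair} and Lemma~\ref{L:D}, both $\Gamma_nP_{>\kappa|\xi_n|}u_n$ and
$\Gamma_nP_{>\kappa|\xi_n|}u_n'$ are precompact in each $L^1(Q_{R'})$. Together
with \eqref{slow}, this shows that $\Gamma_nu_n$ and $\Gamma_nu_n'$ converge
locally along a subsequence. The second sequence has spatial frequencies in
$\{|\xi|\geq|\xi_n|/2\}$, so its limit is zero. By \eqref{nontrivial}, the
limit $V$ of $\Gamma_nu_n$ is nonzero.

Similarly, $\Gamma_nP_{\leq|\xi_n|/4}u_n$ and
$\Gamma_nP_{\leq|\xi_n|/4}F(u_n)$ have frequencies in
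$\{|\xi|\geq|\xi_n|/2\}$ and tend weakly to zero. By \eqref{fast},
\[
\Gamma_nP_{>|\xi_n|/4}u_n\to V,\qquad
\Gamma_nP_{>|\xi_n|/4}F(u_n)\to F(V),
\]
weak-$*$ in $L^\infty_tX$ and $L^\infty_tY$, respectively. Hence
$0<\|V\|_{L^\infty_tX}\lesssim\liminf\alpha_n$, so $\alpha_n\sim1$. Finally,
\eqref{pair} and \eqref{weakD} give $V=\D F(V)$, after modifying $V$ on a null
set of times.
\end{proof}

\subsection{Proof of Theorem \ref{T:ancient}(i)}

We begin with backward uniqueness. As in the exclusion of finite-time blowup in
\cite{KV,Murphy}, it comes from conservation of mass.

\begin{lemma}\label{L:unique}
If $U\in\K$ and $U(0)=0$, then $U=0$.
\end{lemma}

\begin{proof}
Fix $T$ and let $m(N)=\sup_{-T\leq t\leq0}\|U_{>N}(t)\|_X$. By \eqref{ancient},
\begin{equation}\label{back}
U_{>N}(t)=i\int_t^0e^{i(t-t')\Delta}P_{>N}F(U(t'))\,dt' .
\end{equation}
For $M\leq1$ and $|t|\leq T$, the operator $e^{it\Delta}$ is uniformly bounded
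on functions in $X$ with frequencies $O(M)$. So Bernstein's inequality and
\eqref{Fhigh} give $\|P_MU(t)\|_X\lesssim_TM^2m(M/4K)$. For dyadic $N\leq1$,
\[
m(N)\lesssim_T1+\sum_{N<M\leq1}M^2m(M/4K).
\]
A bound $m(N)\lesssim N^{-\sigma}$ thus improves to
$m(N)\lesssim N^{-\max\{\sigma-1,0\}}$. Starting from $\sigma=\gamma$, we find
that $m$ is bounded. On $[-T,0]$ we then have $U\in L^\infty_tX$, and
$F(U)\in L^\infty_tL^{r'}_x$ by \eqref{interp} and \eqref{Fr}. We let $N\to0$
in \eqref{back} and apply \eqref{mass}. As $\bar UF(U)$ is real,
$\|U(t)\|_2=0$.
\end{proof}

The next lemma is a version of the step that breaks scaling in \cite{KV}.

\begin{lemma}\label{L:decay}
For all $A,B$ there is $\eta>0$ with the following property. Let $U\in\K$
satisfy $A(U)\leq A$ and $\|U_{>N}\|_{L^\infty_tX}\leq BN^{-\gamma}$ for all
$N$. If $\|P_NU\|_{L^\infty_{t,x}}\leq\eta N^{2/p}$ for all dyadic
$N\leq\frac12$, then $U\in\B$.
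\end{lemma}

\begin{proof}
Let $m(N)=\|U_{>N}\|_{L^\infty_tX}$. For dyadic $N\leq\frac12$, write
\[
F(U)-F(U_{\leq N/K})=[F(U)-F(U_{\leq1/2})]+[F(U_{\leq1/2})-F(U_{\leq N/K})].
\]
We estimate both brackets by \eqref{FY}, using Lemma~\ref{L:weak} for the
second. With \eqref{support} and Lemma~\ref{L:D}, this gives
$m(N)\leq C+C\eta^{p(1-b/q)}m(N/K)$. Choose $\eta$ so that the coefficient of
$m(N/K)$ is at most $\frac12K^{-\gamma}$. After $j$ iterations,
$m(N)\leq2C+2^{-j}BN^{-\gamma}$. Let $j\to\infty$ and then $N\to0$.
\end{proof}

Now let $U\in\K$ be nonzero, and take $\eta$ from Lemma~\ref{L:decay}. Call
$(t,N)$, with $N$ dyadic, a \emph{bubble} if $|P_NU(t,x)|>\eta N^{2/p}$ at some
point $x$. If there are no bubbles, then $U\in\B$. Otherwise we select bubbles
in the manner of the doubling lemma of \cite{PQS}. We claim that for every $L$
there is a bubble $(t,N)$ such that
\begin{equation}\label{select}
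\text{no bubble $(t',N')$ has $N'\leq N/2$ and $t-LN^{-2}\leq t'\leq t$.}
\end{equation}

If this fails for some $L$, we obtain bubbles $(t_j,N_j)$, at points $x_j$,
with $N_{j+1}\leq N_j/2$ and $|t_j|\leq|t_0|+LN_j^{-2}$. Apply Lemma~\ref{L:K}
to
\[
U_j(t,x)=N_j^{-2/p}U(N_j^{-2}t,\,x_j+N_j^{-1}x).
\]
The times $N_j^2t_j$ are bounded and $|P_1U_j(N_j^2t_j,0)|>\eta$, so the limit
$V\in\K$ is nonzero. But $U(0)\in L^q$ and $N_j\to0$, so
$U_j(0)\rightharpoonup0$. This contradicts Lemma~\ref{L:unique} and proves the
claim.

For $L=n$, take a bubble satisfying \eqref{select}. Translate and rescale so
that it has $t=0$, $x=0$ and $N=1$. By Lemma~\ref{L:K}, the resulting solutions
have a limit $V\in\K$ with the same bounds $A$ and $B$ as $U$. It satisfies
$|P_1V(0,0)|\geq\eta$ and $\|P_NV\|_{L^\infty_{t,x}}\leq\eta N^{2/p}$ for all
dyadic $N\leq\frac12$. By Lemma~\ref{L:decay}, $V\in\B$. \qed

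\subsection{Proof of Theorem \ref{T:ancient}(ii)}

Assume $\B=\{0\}$, so that $\K=\{0\}$ by part (i). Let $u$ be as in
Theorem~\ref{T:main} and let $z(t)=e^{it\Delta}u_0$. Bernstein's inequality
gives
\begin{equation}\label{bernstein}
N^\gamma\|g_{>N}\|_b\lesssim\|g\|_{\dot H^{s_c}} .
\end{equation}

\emph{Step 1. There is $B=B(A,E)$ such that
$\|u_{>N}(t)\|_X\leq BN^{-\gamma}$ for all $N>0$ and $0\leq t<T_+$.}
By \eqref{bernstein}, $N^\gamma\|u_{>N}(t)\|_X$ is bounded on compact time
intervals. If the claim fails, there are solutions $u_n$ with the same bounds
$A,E$, and $t_n$, $N_n$ such that
\[
N_n^\gamma\|P_{>N_n}u_n(t_n)\|_X\geq
\tfrac12\sup_{0\leq t\leq t_n}\sup_NN^\gamma\|P_{>N}u_n(t)\|_X\to\infty .
\]
Translate $t_n$ to $0$ and extend by zero to the past. By \eqref{bernstein},
Proposition~\ref{P:B} applies with $J_n=(-\infty,0]$. It produces a nonzero
element of $\B$, which is impossible.

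\emph{Step 2. For $\eta>0$ let
$\Omega(t)=\{N\in2^{\mathbb Z}:\|P_Nu(t)\|_\infty>\eta N^{2/p}\}$ and
$h(t)=\sum_{N\in\Omega(t)}N^2$. Then $\int_0^{T_+}h\,dt\leq C(A,E,\eta)$.}
There is $L=L(A,E,\eta)$ such that, whenever $N\in\Omega(t)$,
\[
M^\gamma\|P_Mz(t')\|_b\geq L^{-1}\quad\text{for some dyadic }
M\in[N/L,LN]\text{ and }t'\in[t-LN^{-2},t].
\]
Indeed, otherwise take counterexamples with $L=n$, normalized so that $t=0$,
$N=1$ and $|P_1u_n(0,0)|>\eta$. For fixed $N$ and large $n$,
\eqref{bernstein} gives
$\|P_{>N}z_n(t)\|_X\lesssim n^{-1}N^{-\gamma}+n^{-\gamma}$ on $[-n,0]$. By
Step~1 and Lemma~\ref{L:K}, we obtain a nonzero element of $\K$, which is again
impossible.

As $|t-t'|M^2\leq L^3$, we also have
$M^\gamma\|P_Mz(t)\|_b\gtrsim_L1$. Define $a>2$ by
$\frac2a=\frac d2-\frac db=s_c-\gamma$. By Lemma~\ref{L:str},
\[
\int_0^{T_+}h\,dt\lesssim_L\sum_MM^{2+a\gamma}\|P_Mz\|^a_{L^a(\R;L^b)}
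\lesssim\sum_M\big(M^{s_c}\|P_Mu_0\|_2\big)^a\lesssim E^a .
\]

\emph{Step 3. Conclusion.} For a compact interval $J\subset[0,T_+)$, let
\[
Z(J)^2:=\sum_NN^{2s_c}\|u_{>N}\|^2_{L^\infty(J;L^2)\cap L^2(J;L^{r,2})} .
\]
This is finite by Theorem~\ref{T:lwp}, Lemma~\ref{L:str} and the
Littlewood--Paley inequality. By interpolation, Bernstein and
Littlewood--Paley, it controls the two norms in Theorem~\ref{T:main} on $J$.

We split $u(t)$ and $u_{\leq N/K}(t)$ into the dyadic pieces outside
$\Omega(t)$ and those in $\Omega(t)$. Lemma~\ref{L:weak} applies to the former,
while the latter sum to $O(h(t)^{1/p})$ in $L^\infty$. Therefore
\[
|F(u)-F(u_{\leq N/K})|\lesssim(\rho_N+h)\,|u_{>N/K}|,\qquad
\|\rho_N(t)\|_{L^{d/2,\infty}}\lesssim\eta^{p(1-b/q)} .
\]
We use \eqref{support} and Lemma~\ref{L:str}, placing the two contributions in
$L^2_tL^{r',2}_x$ and $L^1_tL^2_x$. This yields
\[
Z(J)\lesssim\|u(\inf J)\|_{\dot H^{s_c}}
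+\big(\eta^{p(1-b/q)}+\|h\|_{L^1(J)}\big)Z(J),
\]
with a constant independent of $\eta$. Fix $\eta$ small. By Step~2, $[0,T_+)$
is a union of $C(A,E)$ intervals on each of which the last term can be
absorbed. Hence $Z(J)\leq C(A,E)$ for every $J$, and Theorem~\ref{T:lwp}
completes the proof. The backward statement follows by time reversal. \qed

\section{Reduction to almost periodic solutions}\label{S:ap}

For $U\in\B$ and $t_1<t$, let
\[
z_{t_1}(t):=e^{i(t-t_1)\Delta}U(t_1)
=-i\int_{-\infty}^{t_1}e^{i(t-t')\Delta}F(U(t'))\,dt' .
\]
The following lemma is a one-sided form of the double Duhamel argument of
\cite{KV,Tao}, and requires $d\geq5$ for the same reason.

\begin{lemma}[Finite mass]\label{L:mass}
If $U\in\B$, then $U\in C((-\infty,0];L^2)$ and $\|U(t)\|_2$ is constant.
\end{lemma}

\begin{proof}
We have $U\in L^\infty_tL^k_x$ for $b<k\leq q$, and
$F(U)\in L^\infty_tL^{r'}_x$. Since $d\geq5$ and $p\geq2$, we have
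$r\leq(p+1)\frac{2d}{d+4}\leq q$. So $F(U)\in L^\infty_tL^k_x$ for some
$1\leq k<\frac{2d}{d+4}$. For any such $k$, the exponent
$\nu:=d(\frac1k-\frac12)$ exceeds $2$, and
\begin{equation}\label{old}
\|z_{t_1}(t)\|_{k'}\lesssim(t-t_1)^{1-\nu}\|F(U)\|_{L^\infty_tL^k_x}.
\end{equation}
The function $w=U-z_{t_1}$ solves $(i\partial_t+\Delta)w=F(U)$ with
$w(t_1)=0$, and $\Im(\bar wF(U))=-\Im(\bar z_{t_1}F(U))$. We use
Lemma~\ref{L:str} on $[t_1,t_1+L]$, and \eqref{mass} and \eqref{old}
afterwards. For $t\geq t_1+L$ this gives
\begin{equation}\label{massbound}
\|U(t)-z_{t_1}(t)\|_2^2\lesssim\|F(U)\|^2_{L^2([t_1,t_1+L];L^{r'})}
+L^{2-\nu}\|F(U)\|^2_{L^\infty_tL^k_x}.
\end{equation}
Take $L=1$ and let $t_1\to-\infty$. By \eqref{old}, $U(t)\in L^2$. Continuity
and conservation of mass follow from \eqref{mass}.
\end{proof}

Let $\B(A)$ be the set of $U\in\B$ with $A(U)\leq A$ and $\|U(t)\|_2\leq1$.
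By scaling, any nonzero element of $\B$ can be given unit mass without changing
$A(U)$. On $\B(A)$, the functions $F(U)$ are uniformly bounded in
$L^\infty_t(L^1\cap L^{q/(p+1)})$. We may therefore take $k=1$ in \eqref{old}
and \eqref{massbound}. Interpolating \eqref{old} with
$\|z_{t_1}(t)\|_2\leq1$, we find
\begin{equation}\label{beta}
\|z_{t_1}(t)\|_X\lesssim(t-t_1)^{-\beta}\qquad(U\in\B(A)).
\end{equation}

\begin{lemma}[Splitting]\label{L:split}
Let $U_n\in\B(A)$. Along a subsequence, $U_n$ converges locally to some
$V\in\B(A)$, and $U_n(t_n)\rightharpoonup V(t)$ whenever $t_n\to t$. If
$\|U_n(0)-V(0)\|_X\not\to0$, then a subsequence of some Galilean transforms
$\Gamma_{x_n,\xi_n}U_n$ converges in the same sense to a nonzero $W\in\B(A)$,
and
\begin{equation}\label{decouple}
\|V(t)\|_q^q+\|W(t)\|_q^q\leq\sup_nA(U_n)^q
\quad\text{for all but at most one }t .
\end{equation}
In particular, if $\|U_n(0)\|_X\gtrsim1$, then some Galilean transforms of
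$U_n$ have a nonzero subsequential limit.
\end{lemma}

\begin{proof}
The first assertion follows from $U_n=\D F(U_n)$, Lemma~\ref{L:D} and
\eqref{weakD}. For the second, apply Lemma~\ref{L:tube} to
$f_n=F(U_n)-F(V)$ with $N_n=0$. For $k=1$ and $k=\frac q{p+1}$ we obtain
\[
1\lesssim\|f_n^{\langle\ell_n\rangle}\|_{L^\infty_tL^k_x}
\lesssim\ell_n^{\frac dc-\frac dk}.
\]
As $1<c<\frac q{p+1}$, this means that $\ell_n\sim1$. After adjusting the
parameters, $\|\Gamma_{x_n,\xi_n}f_n\|_{L^1(Q_R)}\gtrsim1$.

Since $f_n\to0$ in $L^1_{\rm loc}$, we must have $|x_n|+|\xi_n|\to\infty$.
Along a subsequence the direction of $(x_n,\xi_n)$ converges, and then
$|x_n+2t\xi_n|\to\infty$ for all but at most one $t$. By dominated convergence,
$\Gamma_{x_n,\xi_n}F(V)\to0$ in $L^1(Q_R)$. Hence any subsequential limit $W$
of $\Gamma_{x_n,\xi_n}U_n$ is nonzero. Balls of a fixed radius about $0$ and
$x_n+2t\xi_n$ are eventually disjoint, so weak lower semicontinuity gives
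\eqref{decouple}. For the last assertion, use $V$ if $V\neq0$, and $W$
otherwise.
\end{proof}

\begin{lemma}[Persistence]\label{L:lower}
There is $\eta_0=\eta_0(A)>0$ such that every $U\in\B(A)$ of unit mass
satisfies $\liminf_{t\to-\infty}\|U(t)\|_X\geq\eta_0$.
\end{lemma}

\begin{proof}
As $t_1\to-\infty$, the unit vectors $z_{t_1}(0)$ tend weakly to zero in $L^2$.
So the left side of \eqref{massbound} at $t=0$ tends to $2$. Fix $L=L(A)$
large. By \eqref{Fr} and \eqref{interp}, every interval $[t_1,t_1+L]$ with
$t_1$ sufficiently negative contains a time $t'$ with $\|U(t')\|_X\gtrsim1$.
The implicit constant does not depend on $U$.

If the lemma fails, then after time translations we obtain $U_n\in\B(A)$ and
$t_n\in[-L,0]$ with $\|U_n(0)\|_X\gtrsim1$ and $\|U_n(t_n)\|_X\to0$.
Lemma~\ref{L:split} then gives a nonzero element of $\B$ that vanishes at some
time. This contradicts conservation of mass.
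\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ap}]
Let $A=A_*+1$ and $\eta_0=\eta_0(A)$. By interpolation, there is $\eta_1>0$
such that
\begin{equation}\label{eta1}
\|g\|_2\leq1\ \text{ and }\ \|g\|_X\geq\eta_0/4
\quad\Longrightarrow\quad\|g\|_q\geq\eta_1 .
\end{equation}
By Lemma~\ref{L:lower} and scaling, every nonzero $W\in\B(A)$ has
$\|W(t)\|_q\geq\eta_1$ for all sufficiently negative $t$. Choose $U\in\B(A)$ of
unit mass with
\begin{equation}\label{minimal}
A(U)^q-\eta_1^q<A_*^q .
\end{equation}
After a time translation, $\|U(t)\|_X\geq\eta_0/2$ for all $t\leq0$.

If $\delta$ is small and $|S|\leq\delta$, then $\|1_SU(t)\|_X\leq\eta_0/4$ by
H\"older's inequality. By \eqref{eta1},
$\|U(t)\|_{L^q(\R^d\setminus S)}\geq\eta_1$. Thus \eqref{smallsets} follows
from \eqref{minimal}.

Next, let $t_n\leq0$ be arbitrary. By Lemma~\ref{L:split}, suitable Galilean
transforms $U_n$ of $U(t_n+\cdot)$ converge along a subsequence to a nonzero
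$V\in\B(A)$. We claim that $U_n(0)\to V(0)$ in $X$. If not, \eqref{decouple}
gives $\|V(t)\|_q^q\leq A(U)^q-\eta_1^q$ for all sufficiently negative $t$. A
time translate of $V$, which is nonzero by conservation of mass, then
contradicts the definition of $A_*$. The sequence $U_n(0)$ is bounded in
$L^2\cap L^q$, so it also converges in $L^b$.

For each $t$, choose a point $(x(t),\xi(t))$ at which
\[
(x,\xi)\mapsto\Big|\int U(t,y)e^{-iy\cdot\xi}e^{-|y-x|^2}\,dy\Big|
\]
attains at least half of its supremum. The corresponding function for $V(0)$ is
not identically zero, tends to zero at infinity, and is the uniform limit of
those for $U_n(0)$. Hence $(x(t_n),\xi(t_n))$ stays within a bounded distance
of the parameters that define $U_n$. This proves that
$\{e^{-ix\cdot\xi(t)}U(t,x+x(t))\}$ is precompact in $L^b$.

Finally, we show that $|\xi(t)-\xi(t')|\lesssim_U1$ for $t-1\leq t'\leq t$.
Suppose this fails along $t_n,t_n'$, and let
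$U_n=\Gamma_{x(t_n),\xi(t_n)}[U(t_n+\cdot)]$. By precompactness, $U_n(0)$ has a
nonzero strong limit, while $U_n(t_n'-t_n)\rightharpoonup0$ because its
frequency center tends to infinity. The limit of $U_n$ is thus a nonzero
element of $\B$ that vanishes at some time, which is impossible. We may
therefore replace $\xi$ by the piecewise linear function with the same values
at the integers. This is a bounded change, so it preserves precompactness.
\end{proof}

\section{Additional regularity}\label{S:regularity}

The frequency center $\xi(t)$ need not be bounded. However, it takes time
$\gtrsim N$ to move a distance $N$, and by \eqref{beta} and \eqref{choice} the
radiation of that age is smaller than $N^{-1/2}$. This allows us to apply the
results of Section~\ref{S:ancient} to $U$ itself. From now on, constants may
depend on $U$.

\begin{proof}[Proof of Proposition \ref{P:reg}]
Let $\Pi(N)=\sup_{t\leq0}\|v_{>N}(t)\|_X$. By almost periodicity,
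$\Pi(N)\to0$ as $N\to\infty$. Using \eqref{choice}, choose
\[
\tfrac1{2\theta}<\sigma_1<\beta,\qquad\tfrac{\sigma_1}\beta<\mu<1,\qquad
\sigma:=\min\{\gamma,\sigma_1\}.
\]
Given $t_n\leq0$ and dyadic $N_n\to\infty$, let $T_n=N_n^\mu$ and consider the
Duhamel pairs
\[
u_n=1_{[-T_n,0]}\,\Gamma_{0,\xi(t_n)}[U(t_n+\cdot)],\qquad
z_n(t)=1_{[-T_n,0]}(t)\,e^{i(t+T_n)\Delta}u_n(-T_n).
\]
On $[t_n-T_n,t_n]$ the function $\xi$ varies by $O(T_n)=o(N_n)$. Together with
\eqref{beta}, this shows that for each fixed $\kappa>0$ and large $n$,
\begin{equation}\label{window}
\|P_{>\kappa N_n}u_n\|_{L^\infty_tX}\lesssim\Pi(\kappa N_n/4),\qquad
\sup_{-T_n/2\leq t\leq0}\|z_n(t)\|_X\lesssim T_n^{-\beta}=o(N_n^{-\sigma}).
\end{equation}

We record a consequence of \eqref{smallsets}. If $\ell_n\to0$ and
$\Gamma_{x_n,\xi_n}u_n^{[\ell_n]}$ converges locally to $V\in\B\cup\K$, then
\begin{equation}\label{nolimit}
V=0 .
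\end{equation}
Indeed, a fixed ball in the new variables corresponds to a set of measure
$O(\ell_n^d)$ in the old ones, so $A(V)<A_*$. Now use the definition of $A_*$
and Theorem~\ref{T:ancient}(i).

We claim that
\begin{equation}\label{Pi}
\Pi(N)\lesssim N^{-\sigma}\qquad(N\geq1).
\end{equation}
It suffices to consider dyadic $N$. If \eqref{Pi} fails, there are dyadic
$N_n\to\infty$ with $N_n^\sigma\Pi(N_n)\to\infty$ and
$M^\sigma\Pi(M)\leq N_n^\sigma\Pi(N_n)$ for all dyadic $1\leq M\leq N_n$.
Choose $t_n$ so that $\alpha_n:=\|P_{>N_n}v(t_n)\|_X\geq\frac12\Pi(N_n)$. By
\eqref{window} and $\sigma\leq\gamma$, the hypotheses of
Proposition~\ref{P:B} hold with $J_n=[-T_n/2,0]$. We obtain a nonzero limit in
$\B$ at scales $\ell_n\sim\alpha_n^{1/\gamma}\to0$. This contradicts
\eqref{nolimit} and proves \eqref{Pi}.

If $\sigma=\sigma_1$, the proposition follows from \eqref{Pi} and
\eqref{interp}, because $\theta\sigma_1>\frac12$.

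Suppose instead that $\sigma=\gamma$. We claim that
$\|P_Nv\|_{L^\infty_{t,x}}=o(N^{2/p})$ as $N\to\infty$. If not, choose
$t_n,x_n,N_n$ with $|P_{N_n}v(t_n,x_n)|\gtrsim N_n^{2/p}$. Translate $u_n$ by
$x_n$ and rescale it with $\ell_n=N_n^{-1}$. By \eqref{window} and \eqref{Pi},
Lemma~\ref{L:K} applies and gives $V\in\K$ with $P_1V(0,0)\neq0$. This again
contradicts \eqref{nolimit}. Consequently, uniformly in $t$,
\[
\|P_Nv(t)\|_r\lesssim\|P_Nv(t)\|_X^{b/r}\|P_Nv(t)\|_\infty^{1-b/r}
=o\big(N^{\frac2p-\frac dr}\big)=o(N^{1-s_c}).
\]
Since $s_c\geq\frac32$, summing over frequencies finishes the proof.
\end{proof}

\section{The interaction Morawetz inequality}\label{S:morawetz}

We use the interaction Morawetz inequality of \cite{CKSTT}, in the form with a
forcing term given in \cite{Visan}; see also \cite[\S7]{Clay}. For a function
$w$ on $\R^d$, define
\[
\Phi(x)=\int\frac{x-y}{|x-y|}\,|w(y)|^2\,dy,\qquad
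\Psi(y)=\int\frac{x-y}{|x-y|}\cdot\Im(\bar w\nabla w)(x)\,dx,
\]
and $\mathcal M(w)=2\int\Psi|w|^2\,dy$.

\begin{proposition}[Interaction Morawetz inequality]\label{P:morawetz}
Let $w$ be locally Lipschitz in time with values in $H^k$ for every $k$, and
let $(i\partial_t+\Delta)w=F(w)+e$. Then, for almost every $t$,
\[
\frac d{dt}\mathcal M(w)\geq
(d-1)(d-3)\iint\frac{|w(x)|^2|w(y)|^2}{|x-y|^3}\,dx\,dy+\mathcal E(w,e),
\]
where
\[
\mathcal E(w,e)=2\Re\int e\,\big(2\Phi\cdot\nabla\bar w
+(\nabla\cdot\Phi)\bar w\big)\,dx+4\int\Psi\,\Im(\bar we)\,dy .
\]
\end{proposition}

The kernel $\frac{x-y}{|x-y|}$ is odd, so $\mathcal M(w)$ is unchanged when $w$
is multiplied by $e^{ix\cdot\xi}$. As $\mathcal E(w,e)$ is the derivative of
$\mathcal M$ at $w$ in the direction $-ie$, it is unchanged when $w$ and $e$
are both multiplied by $e^{ix\cdot\xi}$. We apply the inequality after
truncating about the moving frequency center, a device that Dodson
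\cite{Dodson} used for the mass-critical equation.

\begin{theorem}\label{T:rigid}
There is no solution $U$ with the properties listed in Theorem~\ref{T:ap}.
\end{theorem}

\begin{proof}
Suppose there is one. For a large dyadic $N$, let $P(t)$ be the multiplier with
symbol $\varphi((\xi-\xi(t))/N)$. The function $PU$ satisfies the hypotheses of
Proposition~\ref{P:morawetz}, with forcing term
$PF(U)-F(PU)+i(\partial_tP)U$. At each time we multiply the function and the
forcing term by $e^{-ix\cdot\xi(t)}$. They become $w=v_{\leq N}$ and
$e_1+e_2$, where
\[
e_1=P_{\leq N}F(v)-F(w),\qquad
\|e_2(t)\|_2\lesssim N^{-1}m_N(t),\qquad
m_N(t):=\|\hat v(t)\|_{L^2(N\leq|\xi|\leq2N)} .
\]
The bound on $e_2$ holds because $\xi(t)$ is Lipschitz. All estimates below are
uniform in $t$, and $o(\cdot)$ refers to $N\to\infty$.

The function $w$ is bounded in $L^2\cap L^q$, and
$|x|^{-1}\in L^\infty+L^{(q/2)'}$. Therefore
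\begin{equation}\label{weights}
\|\Phi\|_\infty+\|\nabla\Phi\|_\infty\lesssim1,\qquad
\|\Psi\|_\infty+\|\nabla\Psi\|_\infty+|\mathcal M(w)|\lesssim N .
\end{equation}
In particular,
\begin{equation}\label{e2}
|\mathcal E(w,e_2)|\lesssim N\|e_2\|_2\lesssim m_N(t).
\end{equation}

We next show that $\mathcal E(w,e_1)=o(1)$. By Proposition~\ref{P:reg},
\eqref{Fr} and \eqref{Fhigh},
\begin{equation}\label{small}
\|v_{>N/8}\|_r+\|P_{>N/8}F(v)\|_{r'}+\|e_1\|_{r'}=o(N^{-1/2}).
\end{equation}
Also $\|w\|_r+\|F(v)\|_{r'}\lesssim1$ and
\[
\|\nabla w\|_r\lesssim1+\sum_{1<M\leq N}M\|P_Mv\|_r=o(N^{1/2}).
\]
Hence the first integral in $\mathcal E(w,e_1)$ is $o(1)$.

In the second integral $\Psi$ may have size $N$, so we need two small factors.
Since $\bar wF(w)$ and $\bar vF(v)$ are real,
\[
\Im(\bar we_1)=-\Im\big(\overline{v_{>N}}\,F(v)\big)
-\Im\big(\bar w\,P_{>N}F(v)\big).
\]
By the support properties of the Fourier transforms, it follows that
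\[
\Big|\int\Psi\,\Im(\bar we_1)\Big|\leq
\|v_{>N}\|_r\|P_{>N/2}(\Psi F(v))\|_{r'}
+\|P_{>N}F(v)\|_{r'}\|P_{>N/2}(\Psi w)\|_r .
\]
For any $g$ we have $P_{>N/2}(\Psi_{\leq N/8}\,g_{\leq N/8})=0$, while
$\|\Psi_{>N/8}\|_\infty\lesssim N^{-1}\|\nabla\Psi\|_\infty\lesssim1$. Thus
\[
\|P_{>N/2}(\Psi g)\|_k\lesssim N\|g_{>N/8}\|_k+\|g\|_k .
\]
By \eqref{small}, the second integral is
$o(N^{-1/2})\big(o(N^{1/2})+O(1)\big)=o(1)$, as required.

By almost periodicity and $\inf_t\|U(t)\|_X>0$, there is a fixed radius such
that, for all large $N$, the mass of $w(t)$ in the ball of that radius about
$x(t)$ is bounded below. So the main term in Proposition~\ref{P:morawetz} is at
least some $c_0>0$ independent of $t$ and $N$. We integrate over $[-T,0]$ and
use \eqref{weights} and \eqref{e2}. There is $N_0$ such that for all dyadic
$N\geq N_0$ and all $T>0$,
\[
\frac{c_0}2\leq\frac{CN}T+\frac CT\int_{-T}^0m_N(t)\,dt .
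\]
Now average this inequality over $N=N_0,2N_0,\dots,2^{J-1}N_0$. Since
$\sum_Nm_N(t)^2\lesssim\|U(t)\|_2^2=1$, the Cauchy--Schwarz inequality gives
\[
\frac{c_0}2\leq\frac{C2^JN_0}T+\frac C{\sqrt J}.
\]
Letting $T\to\infty$ and then $J\to\infty$, we reach a contradiction.
\end{proof}

Theorems~\ref{T:ap} and \ref{T:rigid} show that $\B=\{0\}$. By
Theorem~\ref{T:ancient}(ii), this proves Theorem~\ref{T:main}.

\end{document}
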